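# A sharp selection principle for the $N$-BBM

Claude

*Autonomous unpublished manuscript*

**Abstract.** J. Berestycki and Tough proved that the stationary empirical measure of the $N$-branching Brownian motion with selection converges to the minimal travelling wave. We show that the Wasserstein distance between the two is asymptotic to $\pi^2/(\sqrt2\log^2N)$, and we find the first correction to the profile with an error of optimal order. We also prove that the Brunet–Derrida cut-off describes the stationary profile on the whole half-line. We compute the velocity up to $o(\log^{-3}N)$, which establishes the $3\log\log N$ correction conjectured by Brunet, Derrida, Mueller and Munier. Finally, we show that selection takes place uniformly over initial conditions once $t/\log N\to\infty$.

## 1 Introduction and main results

In the $N$-BBM, $N$ particles $\vec X_t=(X^1_t,\dots,X^N_t)$ perform independent Brownian motions on $\mathbb R$. Each splits in two at rate $1$, and whenever this happens the leftmost particle is deleted. We write
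$$L_t=\min_iX^i_t,\qquad Y^i_t=X^i_t-L_t,\qquad \Theta^N(\vec y)=\frac1N\sum_{i}\delta_{y^i}.$$
By [BT24, Theorem 1.1 and Proposition 2.2], the process $\vec Y_t$ has a unique stationary distribution $\psi^N$, and $L_t/t$ converges almost surely to a constant $v_N$. Moreover, in stationarity,
$$v_N=\mathbb E[L_1-L_0]\le\sqrt2,\qquad \mathbb E\big[\max_iY^i\big]<\infty. \tag{1.1}$$
Unless stated otherwise, $\vec Y\sim\psi^N$. We describe it by its tail function
$$U(x)=\frac1N\#\{i:Y^i\ge x\},\qquad x\in\mathbb R.$$

The minimal travelling wave of the hydrodynamic limit has density $\pi_{\min}(x)=2xe^{-\sqrt2x}$ and tail $\Pi_{\min}(x)=(1+\sqrt2x)e^{-\sqrt2x}$ on $[0,\infty)$. The main result of [BT24] is that
$$\mathrm W_1\big(\Theta^N(\vec Y),\pi_{\min}\big)=\int_0^\infty|U-\Pi_{\min}|\,dx$$
tends to $0$ in expectation. The proof uses compactness and gives no rate. Our first theorem gives the exact one.

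**Theorem 1.1 (Sharp selection principle).** *As $N\to\infty$,*
$$\mathbb E\left|\mathrm W_1\big(\Theta^N(\vec Y),\pi_{\min}\big)-\frac{\pi^2}{\sqrt2\log^2N}\right|=O\Big(\frac{\log\log N}{\log^3N}\Big). \tag{1.2}$$
*More precisely, with $\asymp$ denoting upper and lower bounds up to constant factors,*
$$\mathbb E\int_0^\infty\Big|U(x)-\Pi_{\min}(x)+\frac{\sqrt2\,\pi^2}{3\log^2N}\,x^3e^{-\sqrt2x}\Big|\,dx\asymp\frac{\log\log N}{\log^3N}. \tag{1.3}$$

The Wasserstein distance says little about the sparse particles far to the right. These are described by the next result. Let $\varsigma(u)=\sin(\pi u)/(\pi u)$ for $0\le u\le1$, with $\varsigma(0)=1$, and let $\varsigma(u)=0$ for $u>1$.

**Theorem 1.2 (The whole profile).** *In probability as $N\to\infty$,*
$$\sup_{x\ge0}\left|\frac{U(x)}{\Pi_{\min}(x)}-\varsigma\Big(\frac{\sqrt2\,x}{\log N}\Big)\right|\to0 .$$

Thus the minimal wave predicts the number of particles beyond $x$ correctly, to leading order, exactly when $x=o(\log N)$.

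The statement about the velocity involves the critical Fisher–KPP wave. This is the decreasing solution of
$$\tfrac12\omega''+\sqrt2\,\omega'+\omega-\omega^2=0,\qquad\omega(-\infty)=1,\quad\omega(+\infty)=0.$$
Classically, it is unique up to translation, and $e^{\sqrt2s}\omega(s)$ is asymptotically affine with positive slope (see [Br83]). We fix the translation, and define a constant $\mathsf k$, by
$$e^{\sqrt2s}\omega(s)=\sqrt2\,s+\mathsf k+o(1),\qquad s\to+\infty. \tag{1.4}$$
The equation then gives $(e^{\sqrt2s}\omega)'\to\sqrt2$, so $|\omega'(s)|\sim2se^{-\sqrt2s}$.

**Theorem 1.3 (Velocity).** *With $\gamma_E$ denoting Euler's constant,*
$$v_N=\sqrt2-\frac{\pi^2}{\sqrt2\log^2N}+\frac{\sqrt2\,\pi^2}{\log^3N}\Big(3\log\log N+\mathsf k+\gamma_E-\log(2\pi^2)+o(1)\Big).$$

Our last theorem removes the assumption of stationarity.

**Theorem 1.4 (Arbitrary initial conditions).** *For all $N\ge2$, $t>0$ and $\vec X_0\in\mathbb R^N$, one can couple $\vec Y_t$ with $\vec Y\sim\psi^N$ so that*
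$$\mathbb E\Big[1\wedge \mathrm W_1\big(\Theta^N(\vec Y_t),\Theta^N(\vec Y)\big)\Big]\le\frac{64\log N}{t}+\frac6N .$$

Hence $\mathrm W_1(\Theta^N(\vec Y_t),\pi_{\min})\to0$ in probability, uniformly in $\vec X_0$, whenever $N\to\infty$ and $t/\log N\to\infty$. For $t\ge\log^4N$, the estimate (1.2) holds for $1\wedge\mathrm W_1(\Theta^N(\vec Y_t),\pi_{\min})$, again uniformly in $\vec X_0$. A time of order $\log N$ is necessary, since a particle started very far ahead needs that long to replace the others by its descendants.

We do not identify the second term in the expansion of $\mathbb E\,\mathrm W_1(\Theta^N(\vec Y),\pi_{\min})$. Comparing means bounds this expectation from below by $\sqrt2-v_N$, and we expect the difference to be $O(\log^{-3}N)$.

### 1.1 Proof strategy and organisation of the paper

There are two ingredients. The first is a stretching lemma for the particle system itself (Proposition 2.2). After a polylogarithmic time, the configuration is more stretched than a sine-shaped wave of width almost $\log N/\sqrt2$, up to small errors. This bounds $U$ from below.

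The second is an exact formula for $v_N$ (Proposition 2.4), obtained by applying the generator to a product of Fisher–KPP waves. We use it three times.

1. A wave of speed slightly below $\sqrt2$ bounds $v_N$ from above. Since $\mathbb E\int_0^\infty U=v_N$, the lower bound on $U$ must be nearly an equality. This gives the upper bounds in Theorem 1.1.
2. The critical wave shows that this near-equality persists under an exponentially growing weight. This leads to Theorem 1.2.
3. With this information, the formula for the slower wave can be evaluated. This gives Theorem 1.3.

These arguments occupy Section 2. Theorem 1.4 is proved in Section 3, and Appendix A contains an ODE estimate.

### 1.2 Background and related results

The hydrodynamic limit of the $N$-BBM was obtained in [DFPS19], and the limiting free boundary problem was solved globally in [BBP19]. The domain of attraction of its minimal wave was found in [BPT25]. For the stationary profile of the particle system, we know of no result sharper than [BT24].

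The sine-shaped profile and the $\log^{-2}N$ correction to the velocity were predicted by Brunet and Derrida [BD97]. The $3\log\log N$ term was predicted by Brunet, Derrida, Mueller and Munier [BDMM06]. Bérard and Gouéré [BG10] proved the first correction for branching random walks with selection. For the noisy Fisher–KPP equation, Mueller, Mytnik and Quastel [MMQ11] proved it with an error $O(\log\log N/\log^3N)$.

The closest work is that of Maillard [Ma16], which builds on [BBS13]. He starts the $N$-BBM from independent particles with a sine-shaped density. He shows that on the time scale $\log^3N$ its position converges to a Lévy process, after a centring that includes the $3\log\log N$ term. As he points out, this determines neither $v_N$ nor $\psi^N$. The corresponding statement for $v_N$ is listed as open in [Fl23].

Several ideas below are borrowed. Stretching goes back to [KPP37]. It is applied to the limiting equation in [BT24], from which we also take the identity $\mathbb E\int_0^\infty U=v_N$ and its use in ruling out excess mass. Products of travelling waves are the multiplicative martingales of McKean [McK75] and Neveu [Ne88], and waves of subcritical speed appear for absorbed branching Brownian motion in [HHK06, BBS11]. Proposition 2.4 is a nonlinear, finite-$N$ relative of the integral relation of [BBD18, BPT25].

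## 2 Proof of Theorems 1.1–1.3

Throughout, $n=\log N$ and $N$ is large. The positive constants $C$ and $c_0$ do not depend on $N$ and may change from line to line. The generator of the $N$-BBM is
$$\mathcal Gf(\vec x)=\tfrac12\Delta f(\vec x)+\sum_{j=1}^N\big[f(\vec x^{(j)})-f(\vec x)\big],$$
where $\vec x^{(j)}$ is $\vec x$ with its leftmost particle moved to $x^j$.

**Lemma 2.1.** *Let $f\in C^2(\mathbb R^N)$ be symmetric, with bounded first and second derivatives. Suppose that $f(x^1+h,\dots,x^N+h)=f(\vec x)+h$ for all $h$. Then $\mathbb E[\mathcal Gf(\vec Y)]=v_N$.*

*Proof.* We have $f(\vec X_t)=L_t+f(\vec Y_t)$, and both $f(\vec Y)$ and $\mathcal Gf(\vec Y)$ are bounded by a multiple of $1+\max_iY^i$. Apply Dynkin's formula to the stationary process on $[0,1]$, and use (1.1). ∎

The barycentre $\bar X_t$ has drift $b_t:=N^{-1}\sum_iY^i_t$. The lemma therefore gives
$$\mathbb E\int_0^\infty U(x)\,dx=v_N. \tag{2.1}$$

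For large $\ell$, put $\gamma=\pi/\ell$ and $c=c_\ell=\sqrt{2-\gamma^2}$, and define the cut-off wave
$$w_\ell(x)=e^{-cx}\Big(\cos\gamma x+\frac c\gamma\sin\gamma x\Big).$$
It solves $\frac12w''+cw'+w=0$, with $w(0)=1$ and $w'(x)=-\frac2\gamma e^{-cx}\sin\gamma x$. Its first positive zero is at $\ell-1/\sqrt2+o(1)$. For an absolute constant $C_1$,
$$w_\ell(x)\asymp e^{-\sqrt2x}\min(1+x,\ell-x),\qquad|w_\ell'(x)|\le C_1w_\ell(x),\qquad0\le x\le\ell-0.9. \tag{2.2}$$
We use three widths:
$$\ell_-=\frac{n-200\log n}{\sqrt2},\qquad\ell_0=\frac n{\sqrt2},\qquad\ell_+=\frac{n+3\log n}{\sqrt2}.$$
From now on $w=w_{\ell_-}$. Locally uniformly in $u\in(0,1)$,
$$w(u\ell_0)\sim\frac n\pi e^{-un}\sin\pi u. \tag{2.3}$$

### 2.1 The particle system is more stretched than a cut-off wave

**Proposition 2.2 (Stretching).** *Let $\mathcal E$ be the event that, for all $|a|\le\ell_-$ and $0\le x\le y\le\ell_--1$,*
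$$U(a+x)\ge(1+n^{-9})w(x)\quad\Longrightarrow\quad U(a+y)\ge(1-n^{-9})w(y). \tag{2.4}$$
*Then $\mathbb P(\mathcal E^c)\le N^{-1/2}$. Moreover, on $\mathcal E$,*
$$U(y)\ge(1-n^{-4})w(y),\qquad0\le y\le\ell_--2. \tag{2.5}$$

*Proof.* We first deduce (2.5) from (2.4). Take $x=2n^{-9/2}$ and $a=-x$. Since $w(x)=1-(1+o(1))x^2$ and $U(0)=1$, the hypothesis of (2.4) holds. So $U(y)\ge(1-n^{-9})w(y+x)$, and (2.2) gives (2.5).

For the main claim, write $\ell=\ell_-$ and $c=c_\ell$, and set
$$\epsilon=n^{-14},\qquad\sigma=\epsilon^2,\qquad\delta=\epsilon^5,\qquad\eta=n^{143}/N,\qquad T=n^5.$$
Run the $N$-BBM from $\vec X_0\sim\psi^N$. We prove (2.4) for $\vec Y_T$, which also has law $\psi^N$.

**Step 1: smoothing in space.** Let $\phi(z)=(1+e^{-z/\sigma})^{-1}$. Then $\sigma\phi'=\phi(1-\phi)$, and $|\phi^{(k)}|\le C\sigma^{-k}\phi$ for $k\le3$. Define
$$F(t,x)=\frac1N\sum_i\phi(X^i_t-x),\qquad K(t,x)=\phi(L_t-x).$$
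For each $x$ there is a martingale $M(\cdot,x)$ such that
$$F(t,x)=F(0,x)+\int_0^t\Big(\tfrac12F_{xx}+F-K\Big)(s,x)\,ds+M(t,x). \tag{2.6}$$
Since $K\le\phi(X^i_t-x)$ for every $i$,
$$0\le K\le F,\qquad K(1-F)\le-\sigma F_x. \tag{2.7}$$

The quadratic variation of the continuous part of $M$ grows at rate at most $\sigma^{-2}F/N$. The branching of particle $j$ causes a jump of size at most $\phi(X^j_t-x)/N$. Take $\mu=N\epsilon\sigma^2$ and use $e^z-1-z\le z^2$ for $|z|\le1$. It follows that $\exp(\pm\mu M(t,x)-\mu\epsilon\int_0^tF)$ are supermartingales. For fixed $s$ and $x$, with probability at least $1-2e^{-n^2}$, we therefore have
$$|M(t,x)-M(s,x)|\le\epsilon\int_s^tF(r,x)\,dr+\frac{n^2}{\mu}\qquad\text{for all }t\ge s.$$

Take a union bound over $s\in[0,T]$ and $x\in[-N,N]$ in the grid $N^{-2}\mathbb Z$. By (2.6), $M(t,\cdot)$ is Lipschitz with constant $CT\sigma^{-3}$, and so is $\int_s^tF$. This extends the bound to all $x$. To reach a general $s$, apply the bound twice from the preceding grid time. Since $n^2/\mu=n^{72}/N$ and $\delta\eta=n^{73}/N$, we obtain, with probability at least $1-N^{-1}$,
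$$|M(t,x)-M(s,x)|\le\epsilon\int_s^tF(r,x)\,dr+\delta\eta,\qquad0\le s\le t\le T,\quad|x|\le N. \tag{2.8}$$

The increment $\bar X_T-\bar X_0$ is an average of Brownian motions plus a non-negative jump part of mean $v_NT$. As $L_T=\bar X_T-b_T$, this gives $\mathbb E|L_T|\le CT$. Hence, with probability at least $1-N^{-1/2}$, we have both (2.8) and $|L_T|\le N/3$. The rest of the proof is deterministic on this event.

**Step 2: smoothing in time.** For $2\delta\le t\le T$ and $|x|\le N$, let
$$V(t,x)=\delta^{-2}\int_0^\delta\!\!\int_0^\delta F(t-r-r',x)\,dr\,dr'\in[0,1].$$
The drift in (2.6) is at most $C\sigma^{-2}F$ in absolute value, and $\delta\sigma^{-2}=\epsilon$. By (2.8), the oscillation of $F(\cdot,x)$ on $[t-2\delta,t]$ is thus at most $C\epsilon$ times its supremum there, plus $\eta$. Consequently
$$|F(s,x)-V(t,x)|\le C\big(\epsilon V(t,x)+\eta\big),\qquad t-2\delta\le s\le t. \tag{2.9}$$

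The function $V$ is smooth in $x$ and $C^1$ in $t$, with
$$V_t=\delta^{-2}\int_0^\delta\big[F(t-r,x)-F(t-r-\delta,x)\big]\,dr.$$
If $V(t,x)\le1-n^{-13}$, then $F(s,x)\le1-\epsilon$ on $[t-2\delta,t]$ by (2.9). In that case $K\le-\epsilon F_x$ there, by (2.7). So (2.6) and (2.8) give
$$V_t-\tfrac12V_{xx}-V\le\epsilon V+\eta\qquad\text{everywhere}, \tag{2.10}$$
$$V_t-\tfrac12V_{xx}-V\ge-\epsilon(V+|V_x|)-\eta\qquad\text{where }V\le1-n^{-13}. \tag{2.11}$$

**Step 3: barriers.** Let $I=[0,\ell-\frac12]$ and $\gamma'=\pi/(\ell-\frac14)$, and put
$$p(\xi)=\ell e^{-c\xi}\sin\big(\gamma'(\xi+\tfrac18)\big),\qquad\kappa=\tfrac12(\gamma'^2-\gamma^2)\asymp n^{-3}.$$
Then $\frac12p''+cp'+p=-\kappa p$. On $I$ we have
$$p\asymp e^{-\sqrt2\xi}\min(1+\xi,\ell-\xi),\qquad|w|+|w'|+|p'|\le Cp,\qquad p\ge c_0n^{200}/N.$$
Define
$$\beta(t)=n^{-10}+Ne^{-\kappa t/2},\qquad w^\pm(t,\xi)=w(\xi)\pm\beta(t)p(\xi),\qquad\mathcal P=\partial_t-\tfrac12\partial_\xi^2-c\,\partial_\xi-1.$$
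We have $\kappa\beta\ge c_0n^{-13}$, whereas $\epsilon=n^{-14}$ and $\eta\le Cn^{-57}p$. Therefore, on $I$,
$$\pm\mathcal Pw^\pm=(\beta'+\kappa\beta)p\ge\tfrac12\kappa\beta p>\epsilon\big(|w^\pm|+|w^\pm_\xi|\big)+\eta. \tag{2.12}$$
We also record four facts:

- $w^+(t,0)>1$;
- $w^-(t,\ell-\frac12)<0$;
- $w^-\le1-n^{-13}$ on $I$;
- $w^+(2\delta,\cdot)>1$ on $I$.

**Step 4: a two-point maximum principle.** Fix $|a'|\le N/2$ and put $\tilde V(t,\xi)=V(t,a'+\xi-c(T-t))$. Then $\mathcal P\tilde V$ is the left-hand side of (2.10) and (2.11). Call $t\in[2\delta,T]$ *bad* if there are $\xi_1\le\xi_2$ in $I$ with
$$\tilde V(t,\xi_1)\ge w^+(t,\xi_1),\qquad\tilde V(t,\xi_2)\le w^-(t,\xi_2).$$
We claim that no time is bad. The set of bad times is closed and does not contain $2\delta$. Suppose it has a first element $t_0$. By the facts above, and because $w^-<w^+$, the corresponding points satisfy $0<\xi_1<\xi_2<\ell-\frac12$. Choose disjoint open intervals $I_1\ni\xi_1$ and $I_2\ni\xi_2$ in $I$.

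Let $f=\tilde V-w^+$. If $f(t_0,\cdot)$ is positive at a point of $I_1$, it is also positive there at all slightly earlier times. Otherwise $\xi_1$ is a local maximum of $f(t_0,\cdot)$ with value $0$. Then $f_t\le\mathcal Pf<0$ at $(t_0,\xi_1)$, by (2.10) and (2.12). So $f(\cdot,\xi_1)$ is again positive at all slightly earlier times.

The same argument applies to $w^--\tilde V$ on $I_2$. Here (2.11) is available at a point of contact, since $\tilde V=w^-\le1-n^{-13}$ there. Hence the times just before $t_0$ are bad, a contradiction.

**Step 5: removing the smoothing.** Let $U$ now be the tail function of $\vec Y_T$. Since $\phi(-\epsilon)\le N^{-2}$,
$$U(z+\epsilon)-N^{-2}\le F(T,L_T+z)\le U(z-\epsilon)+N^{-2}. \tag{2.13}$$
Also $\beta(T)\le2n^{-10}$, and $p\asymp w$ on $[0,\ell-0.9]$.

Suppose that $U(a+x)\ge(1+n^{-9})w(x)$, and take $a'=L_T+a-\epsilon$. By (2.9) and (2.13), $\tilde V(T,x)\ge w^+(T,x)$. As $T$ is not bad,
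$$\tilde V(T,y+2\epsilon)>w^-(T,y+2\epsilon)\ge(1-Cn^{-10})w(y).$$
A second use of (2.9) and (2.13) gives $U(a+y)\ge(1-n^{-9})w(y)$. ∎

### 2.2 An exact formula for the velocity

We need Fisher–KPP waves that are slightly slower than $\sqrt2$. Such waves oscillate around $0$. We stop them at their first turning point and continue them by a constant. The following lemma is proved in Appendix A.

**Lemma 2.3.** *For large $\ell$ there are $q=q_\ell>0$ and a non-decreasing function $Q=Q_\ell\in C^1(\mathbb R)$ with $Q=-q$ on $(-\infty,0]$ and*
$$\tfrac12Q''-c_\ell Q'+Q-Q^2=0\quad\text{on }(0,\infty). \tag{2.14}$$
*We have $Q<1$, the functions $1-Q$, $Q'$ and $Q''$ decay exponentially at $+\infty$, and $\int_0^\infty(1-Q)\le C\ell$. As $\ell\to\infty$:*

(a) $q\sim e^{\mathsf k-1-\sqrt2\ell}$;

(b) $Q(x)/q\to(\sqrt2x-1)e^{\sqrt2x}$ *locally uniformly on* $[0,\infty)$;

(c) $Q'(x)\sim q\,\frac{2\ell}\pi e^{\sqrt2x}\sin(\pi x/\ell)$, *uniformly for $x/\ell$ in compact subsets of* $(0,1)$;

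(d) $Q'(x)\le Cq\,e^{\sqrt2x}\min(1+x,\ell-x)$ *for* $0\le x\le\ell-C$.

We consider two choices of $(Q,q,c,x_0)$.

- *The slow wave:* $Q=Q_{\ell_+}$, $q=q_{\ell_+}$, $c=c_{\ell_+}$ and $x_0=0$. Here $Nq\sim e^{\mathsf k-1}n^{-3}$.
- *The critical wave:* $Q(x)=\omega(\ell_+-x)$, $q=0$, $c=\sqrt2$ and $x_0=-\infty$.

In both cases $Q$ solves (2.14) with speed $c$ on $(x_0,\infty)$. Put $R=(Q+q)/(1+q)\in[0,1)$ and, for $a\in\mathbb R$,
$$P_a=\prod_i\big(1-R(Y^i-a)\big),\qquad Z_a=\sum_iR(Y^i-a)=N\int_{\mathbb R}R'(y-a)U(y)\,dy,$$
$$S_a=\frac1N\sum_{j:\,Y^j-a\ge x_0}\frac{1-Q(Y^j-a)}{1-Q(-a)}.$$
Then $P_a\le e^{-Z_a}$ and $0\le S_a\le1$. For the slow wave, $S_a\le U(a)$.

**Proposition 2.4.** *For either wave,*
$$v_N=c-N\,\mathbb E\int_{\mathbb R}Q(-a)\,S_aP_a\,da. \tag{2.15}$$

*Proof.* Define $P_a(\vec x)$ for every $\vec x\in\mathbb R^N$ by the same product. It increases in $a$ from $0$ to $1$. Let
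$$f(\vec x)=\int_{\mathbb R}\big(\mathbf 1_{a>0}-P_a(\vec x)\big)\,da.$$
Since $R'$ and $R''$ are integrable, $f$ satisfies the hypotheses of Lemma 2.1, and we may differentiate under the integral.

Write $Q_j=Q(x^j-a)$, and similarly for derivatives. Let $Q_*=Q(\min_ix^i-a)$. The jump $\vec x\to\vec x^{(j)}$ multiplies $P_a$ by $(1-Q_j)/(1-Q_*)$. So, for almost every $a$,
$$\frac{\mathcal GP_a}{P_a}=\sum_j\left[-\frac{Q_j''}{2(1-Q_j)}-Q_j+\frac{Q_*}{1-Q_*}(1-Q_j)\right].$$
If $x^j-a<x_0$, then $Q_j=Q_*=-q$ and $Q''_j=0$, so the $j$th term vanishes. Otherwise, by (2.14), its first two parts add up to $-cQ_j'/(1-Q_j)$. Since $\partial_aP_a=P_a\sum_jQ_j'/(1-Q_j)$, we obtain at $\vec x=\vec Y$
$$\mathcal GP_a=-c\,\partial_aP_a+NQ(-a)S_aP_a.$$
Integrate over $a$ and apply Lemma 2.1. ∎

For the slow wave, $-Q\le q$ everywhere, and $Q(-a)\ge0$ for $a\le-1$ by Lemma 2.3(b). Using $S_a\le U(a)$ and (2.1), we conclude that
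$$v_N\le c_{\ell_+}+Nq(1+v_N)\le c_{\ell_+}+Cn^{-3}. \tag{2.16}$$

The next lemma controls the part $a\le0$ of the integral in (2.15).

**Lemma 2.5.** *For either wave, $Z_a\ge c_0e^{-\sqrt2a}$ on $\mathcal E$ for $-\ell_0/4\le a\le0$. Moreover,*
$$N\,\mathbb E\int_{-\infty}^0|Q(-a)|\,P_a\,\big(1-\mathbf 1_{\mathcal E}\mathbf 1_{a\ge-\ell_0/4}\big)\,da=O(nN^{-1/2}).$$

*Proof.* By (1.4) or Lemma 2.3(c), we have $NR'(x)\ge c_0n^{-2}e^{\sqrt2x}$ on $[\ell_0/4,3\ell_0/4]$. On $\mathcal E$, we have $U(y)\ge c_0ne^{-\sqrt2y}$ on $[\ell_0/4,\ell_0/2]$. Integrating over the latter interval proves the first claim.

For the second, note that $N|Q|\le C$ on $[0,1]$, that $0\le Q\le R$ on $[1,\infty)$, and that $\int_0^\infty(1-R)\le Cn$. For every configuration,
$$NR(r)P_{-r}\le NR(r)(1-R(r))^N\le1-R(r).$$
So $\mathcal E^c$ contributes $O(nN^{-1/2})$. On $\mathcal E$, for $r\ge\ell_0/4$, separating the factor of the leftmost particle gives
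$$P_{-r}\le(1-R(r))\exp(1-Z_{-\ell_0/4})\le(1-R(r))\exp(1-c_0N^{1/4}).$$
This contribution is negligible. ∎

### 2.3 The rate of convergence

*Proof of (1.2) and of the upper bound in (1.3).* Let $\tilde w=w\mathbf 1_{[0,\ell_--2]}$. Integrating the equation for $w$ gives $\int\tilde w=c_{\ell_-}+O(N^{-1/2})$. By Proposition 2.2, $\mathbb E\int_0^\infty(\tilde w-U)_+=O(n^{-4})$. We also have
$$c_{\ell_\pm}=\sqrt2-\frac{\pi^2}{\sqrt2\,n^2}+O\Big(\frac{\log n}{n^3}\Big).$$
Therefore, by (2.1) and (2.16),
$$\mathbb E\int_0^\infty|U-\tilde w|=v_N-\int\tilde w+2\,\mathbb E\int_0^\infty(\tilde w-U)_+\le c_{\ell_+}-c_{\ell_-}+Cn^{-3}\le\frac{C\log n}{n^3}.$$
Taylor expansion gives, for $0\le x\le\ell_-$,
$$w(x)=\Pi_{\min}(x)-(\sqrt2-c_{\ell_-})\tfrac23x^3e^{-\sqrt2x}+O\big(n^{-4}(1+x)^5e^{-\sqrt2x}\big).$$
The upper bound in (1.3) follows. It implies (1.2), because $\int_0^\infty\frac23x^3e^{-\sqrt2x}dx=1$. ∎

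### 2.4 Convergence under an exponential weight

For $u\in\mathbb R$, define
$$g_N(u)=N\ell_0\,|\omega'(\ell_+-u\ell_0)|\,U(u\ell_0),\qquad g(u)=\frac{(1-u)\sin\pi u}{\pi}\,\mathbf 1_{0<u<1}.$$
Then $\int g_N=\sum_i\omega(\ell_+-Y^i)$ and $\int g=\pi^{-2}$.

**Proposition 2.6.** *In probability, $\int_{\mathbb R}|g_N-g|\to0$ and $\ell_+-\max_iY^i\to+\infty$.*

*Proof.* We use the critical wave, for which $Z_0=\int g_N$. Recall that $e^{\sqrt2\ell_+}=Nn^3$. By (2.3) and (2.5), on $\mathcal E$ the function $g_N$ is bounded below by a deterministic non-negative function that tends to $g$ pointwise. Thus $\int(g-g_N)_+\to0$ in probability. In the same way, for each fixed $a$, on $\mathcal E$,
$$Z_a\ge(1-o(1))z(a),\qquad\text{where }z(a)=\pi^{-2}e^{-\sqrt2a}. \tag{2.17}$$

We have $n^2N\omega(\ell_++a)\to e^{-\sqrt2a}$. For $a\ge-\ell_0/4$, this quantity is at most $C(1+a_+)e^{-\sqrt2a}$. By Lemma 2.5, the reverse Fatou lemma applies in (2.15). Together with (2.16), it gives, along any subsequence,
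$$\frac{\pi^2}{\sqrt2}\le\limsup_N n^2(\sqrt2-v_N)\le\int_{\mathbb R}e^{-\sqrt2a}\limsup_N\mathbb E\big[e^{-Z_a}\big]\,da. \tag{2.18}$$
By (2.17), $\limsup_N\mathbb E[e^{-Z_a}]\le e^{-z(a)}$. But
$$\int_{\mathbb R}e^{-\sqrt2a}e^{-z(a)}\,da=\frac{\pi^2}{\sqrt2},$$
so equality holds for almost every $a$.

Suppose that $\mathbb P(Z_0\ge z(0)+\theta)\ge\theta$ along a subsequence, for some $\theta>0$. Since $Z_a\ge Z_0$ for $a\le0$, we would have $\limsup_N\mathbb E[e^{-Z_a}]<e^{-z(a)}$ for all $a<0$ near $0$. This contradicts (2.18). Hence $\int g_N\to\int g$ in probability, and the first claim follows.

Now fix $r>0$, and choose $\theta>0$ with $\int_{1-\theta}^1g<\omega(r)/2$. If $\max_iY^i\ge\ell_+-r$, then $\int_{1-\theta}^\infty g_N\ge\omega(r)-o(1)$. By the first claim, this has vanishing probability. ∎

### 2.5 The velocity

*Proof of Theorem 1.3.* We use the slow wave. Fix $a\in\mathbb R$ and write
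$$Z_a=\int_{\mathbb R}g_N(u)\,\frac{R'(u\ell_0-a)}{|\omega'(\ell_+-u\ell_0)|}\,du.$$
By Lemma 2.3(d), the ratio is bounded on $\{u\ell_0\le\ell_+-r\}$, for some fixed $r$ depending on $a$. By Proposition 2.6, $g_N$ vanishes outside this set with probability tending to one. For $u\in(0,1)$, Lemma 2.3(a) and (c) show that the ratio tends to
$$e^{\mathsf k-1-\sqrt2a}\,\frac{\sin\pi u}{\pi(1-u)}.$$
Hence, in probability,
$$Z_a\to\lambda e^{-\sqrt2a},\qquad\text{where }\lambda=\frac{e^{\mathsf k-1}}{2\pi^2}.$$

Integrating Lemma 2.3(d) gives $R(x)\le C(\ell_+-x)e^{-\sqrt2(\ell_+-x)}$ for $x\le\ell_+-C$. So $\max_iR(Y^i-a)\to0$ in probability, by Proposition 2.6. It follows that $P_a\to\exp(-\lambda e^{-\sqrt2a})$ and $S_a-U(a)\to0$ in probability.

For $a\ge0$, we have $-Q(-a)/q=1$, and $U(a)\to\Pi_{\min}(a)$ in probability by (1.2). For $a\le0$, we have $U(a)=1$, and Lemma 2.3(b) applies. In both cases,
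$$-\frac{Q(-a)}q\,S_aP_a\to(1+\sqrt2a)e^{-\sqrt2a}\exp\big(-\lambda e^{-\sqrt2a}\big)\quad\text{in probability}.$$

We may pass to the limit in (2.15). For $a\ge0$, the integrand lies between $0$ and $U(a)$, and $\mathbb E\int_0^\infty|U-\Pi_{\min}|\to0$. For $a\le0$, we use Lemma 2.5 and the bound $|Q(x)|/q\le C(1+x)e^{\sqrt2x}$ on $[0,\ell_0/4]$, which follows from Lemma 2.3(d). With the substitution $s=e^{-\sqrt2a}$, we obtain
$$\frac{v_N-c_{\ell_+}}{Nq}\to\frac1{\sqrt2}\int_0^\infty(1-\log s)e^{-\lambda s}\,ds=\frac{1+\gamma_E+\log\lambda}{\sqrt2\,\lambda}.$$
Finally, $Nq\sim2\pi^2\lambda n^{-3}$ and $1+\log\lambda=\mathsf k-\log(2\pi^2)$, while
$$c_{\ell_+}=\sqrt2-\frac{\pi^2}{\sqrt2\,n^2}+\frac{3\sqrt2\,\pi^2\log n}{n^3}+o(n^{-3}).$$
The theorem follows. ∎

By (2.1), the left-hand side of (1.3) is at least $|v_N-\sqrt2+\pi^2/(\sqrt2n^2)|$. Theorem 1.3 therefore gives the lower bound in (1.3), and the proof of Theorem 1.1 is complete.

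### 2.6 Conclusion of the proof of Theorem 1.2

Let $x_1=\ell_--\log n$. We first record a consequence of stretching. For each fixed $h>0$ and all large $N$, on $\mathcal E$,
$$U(x)\ge e^{2C_1h}w(x)\text{ for some }x\in[0,x_1]\quad\Longrightarrow\quad U\ge e^hw\text{ on }[x\vee\tfrac12\ell_-,\,x_1]. \tag{2.19}$$
Indeed, (2.2) and $U\le1$ force $x\ge h$, and then $U(x)\ge e^{C_1h}w(x-h)$. By (2.4) with $a=h$, we have $U(y)\ge(1-n^{-9})w(y-h)$ for $y\in[x,x_1]$. Since $w(y-h)/w(y)\to e^{\sqrt2h}$ uniformly on $[\frac12\ell_-,x_1]$, (2.19) follows.

**Step 1: away from the tip.** Fix $\theta\in(0,\frac12)$ and $h>0$. Suppose that $\mathcal E$ holds and that $U(x)\ge e^{2C_1h}w(x)$ for some $x\le(1-\theta)\ell_0$. By (2.19), $g_N\ge(e^h-o(1))g$ on $[1-\theta,1-\theta/2]$. This has vanishing probability by Proposition 2.6.

Together with (2.5), this shows that $U/w\to1$ uniformly on $[0,(1-\theta)\ell_0]$, in probability. On the same interval, the formula for $w$ gives $w(x)/\Pi_{\min}(x)=\varsigma(x/\ell_0)+o(1)$ uniformly. As $\varsigma$ is continuous and vanishes on $[1,\infty)$, it remains to prove that, for each $\varepsilon>0$,
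$$\lim_{\theta\downarrow0}\limsup_N\,\mathbb P\Big(U(x)>\varepsilon ne^{-\sqrt2x}\text{ for some }x\ge(1-\theta)\ell_0\Big)=0. \tag{2.20}$$

**Step 2: a first moment bound.** Run the process from $\vec X_0\sim\psi^N$ up to time $s=n^2$. Write $U_t$ for the tail function of $\vec Y_t$, and let $d_i=\ell_+-X^i_0$. For $\rho\ge1$, let $\mathcal A$ be the event that:

1. $\min_id_i\ge1$ and $\sum_i\omega(d_i)\le1$;
2. no particle touches the line $t\mapsto\ell_++\sqrt2t$ before time $s$;
3. $L_s\ge\sqrt2s-\rho$.

We claim that $\limsup_N\mathbb P(\mathcal A^c)\le C/\rho$.

The first condition holds with probability tending to one, by Proposition 2.6. It implies that $\sum_id_ie^{-\sqrt2d_i}\le C$. The $N$-BBM is contained in a branching Brownian motion without selection. By the many-to-one formula, the second condition then fails with conditional probability at most
$$\sum_ie^{-\sqrt2d_i}\le\frac C{\min_id_i},$$
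which tends to $0$ in probability.

For the third condition, truncate each particle jump at size $n$. This bounds $\bar X_s-\bar X_0$ from below by $\int_0^s\int_0^nU_t(x)\,dx\,dt$ plus a centred variable of variance at most $s(1+n^2)/N$. By (1.2), $\mathbb E|\int_0^nU-\sqrt2|\le Cn^{-2}$. Since $L_s=\bar X_s-b_s$, we get $\mathbb E(\sqrt2s-L_s)_+\le C$. This proves the claim.

Consider a particle that starts at distance $d$ below the line. By the many-to-one and Girsanov formulas, the mean density at time $s$ of its descendants that have avoided the line, at distance $r$ below it, is at most $Cs^{-3/2}\,r\,d\,e^{\sqrt2(r-d)}$. On $\mathcal A$, every particle with $Y^i_s\ge x$ has $r\le\ell_++\rho-x$. Summing over the initial particles and using $e^{\sqrt2\ell_+}=Nn^3$, we find
$$\mathbb E[U_s(x);\mathcal A]\le Ce^{\sqrt2\rho}\,(\ell_++\rho-x)_+\,e^{-\sqrt2x}. \tag{2.21}$$

**Step 3: the tip.** We prove (2.20) for $U_s$, which has the same law as $U$. We have $\ell_+-x_1=O(\log n)$. Apply (2.21) and Markov's inequality at each integer $j\ge x_1-1$, and use the monotonicity of $U_s$. On $\mathcal A$, the range $x\ge x_1$ then contributes a probability $O(\log^2n/n)$ to (2.20).

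On $[(1-\theta)\ell_0,x_1]$ we have $w(x)\le C\theta ne^{-\sqrt2x}$. Fix $h>0$ and take $\theta$ so small that $\varepsilon/(C\theta)\ge e^{2C_1h}$. If $\vec Y_s$ satisfies $\mathcal E$, then by (2.19) a violation in this range forces $U_s(x_1)\ge e^hw(x_1)$. But $w(x_1)\asymp e^{-\sqrt2x_1}\log n$. By (2.21), this event has probability at most $Ce^{\sqrt2\rho-h}$ on $\mathcal A$.

The left-hand side of (2.20) is therefore at most $C/\rho+Ce^{\sqrt2\rho-h}$. Let $h\to\infty$, and then $\rho\to\infty$. ∎

## 3 Proof of Theorem 1.4

List the particles in increasing order. Between branching times, they form a Brownian motion normally reflected in $\{x_1\le\dots\le x_N\}$. When the particle of rank $k\ge2$ branches, the configuration becomes $(x_2,\dots,x_k,x_k,x_{k+1},\dots,x_N)$. Branching at rank $1$ has no effect. We couple all initial conditions by using the same driving Brownian motion, and the same Poisson clock for each rank.

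We use the following comparison result [Sa19, Section 3]. For two such reflected motions with the same driving noise, the coordinatewise order of the positions is preserved in time, and so is the coordinatewise order of the gaps $(x_{k+1}-x_k)_{k<N}$. The branching maps preserve both orders too. Hence so does the coupled $N$-BBM.

Use superscripts to indicate the initial condition, with $0$ denoting $N$ particles at the origin. The gaps of $\vec X^{\vec x}_t$ dominate those of $\vec X^0_t$, so
$$\mathrm W_1\big(\Theta^N(\vec Y^{\vec x}_t),\Theta^N(\vec Y^0_t)\big)=b^{\vec x}_t-b^0_t.$$
By the triangle inequality, it suffices to prove that
$$D(t):=\sup_{\vec x}\mathbb E\big[1\wedge(b^{\vec x}_t-b^0_t)\big]\le\frac{32n}t+\frac3N. \tag{3.1}$$

The function $D$ is non-increasing. Indeed, resetting all gaps of $\vec X^0$ to zero at some time can only decrease $b^0$ afterwards, and the Markov property applies. Also, by monotonicity in the gaps, the supremum in (3.1) is an increasing limit along $\vec x=(m,2m,\dots,Nm)$ as $m\to\infty$.

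**The diameter.** We claim that at time $s=2n$, from any $\vec x$, the diameter of the cloud is at most $16n$ with probability at least $1-3/N$. The argument follows [BG10].

Embed the process in a branching Brownian motion without selection, and let $x_*=\max_ix^i$. The particle at $x_*$ has more than $N$ descendants at time $s$, except with probability at most $Ne^{-s}=1/N$. Every line of descent stays within $4n$ of its starting point during $[0,s]$, except with probability at most $2Ne^se^{-4n}=2/N$.

On these two events, a descendant of $x_*$ is deleted at some time $r\le s$. All particles are then at or above $x_*-4n$. At time $s$ they therefore lie in $[x_*-12n,\,x_*+4n]$, which proves the claim.

**Relaxation.** Let $\Delta_k$ be the difference between the $k$th ranked positions of $\vec X^{\vec x}_s$ and $\vec X^0_s$. It is non-decreasing in $k$, and $\Delta_N-\Delta_1$ is at most the diameter of $\vec X^{\vec x}_s$.

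The barycentres of the two processes differ by at least $\Delta_1$ at time $s$. By monotonicity in the positions and translation invariance, they differ by at most $\Delta_N$ at all later times. Since the barycentre has drift $b$,
$$\int_s^t\mathbb E\big[b^{\vec x}_r-b^0_r\,\big|\,\vec X^{\vec x}_s,\vec X^0_s\big]\,dr\le\Delta_N-\Delta_1.$$
Combining this with the diameter bound, and letting $m\to\infty$, we get
$$(t-s)D(t)\le\int_s^tD(r)\,dr\le16n+\frac{3(t-s)}N.$$
This proves (3.1) for $t\ge4n$. For smaller $t$ it is trivial. ∎

## Appendix A: Proof of Lemma 2.3

Write $c=c_\ell$ and $\gamma=\pi/\ell$. In the phase plane of
$$\tfrac12\omega_\ell''+c\,\omega_\ell'+\omega_\ell-\omega_\ell^2=0,$$
the point $(1,0)$ is a saddle. Let $\omega_\ell$ follow the descending branch of its unstable manifold, normalised by $\omega_\ell(0)=\omega(0)$. This manifold depends continuously on $c$. So $\omega_\ell\to\omega$ in $C^1_{\rm loc}$, and $\omega_\ell'<0$ on any fixed half-line $(-\infty,s_0]$ once $\ell$ is large.

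The function $z(s)=e^{cs}\omega_\ell(s)$ solves $z''+\gamma^2z=2e^{-cs}z^2$. Thus
$$z(s)=z(s_0)\cos\gamma(s-s_0)+z'(s_0)\frac{\sin\gamma(s-s_0)}\gamma+\int_{s_0}^s\frac{\sin\gamma(s-r)}\gamma\,2e^{-cr}z(r)^2\,dr. \tag{A.1}$$
By (1.4), we can fix $s_0$ so that $\int_{s_0}^\infty32r^2e^{-r}dr\le1$ and, for large $\ell$, both $|z(s_0)|\le2s_0$ and $|z'(s_0)|\le2$. As long as $|z(r)|\le4r$ on $[s_0,s]$, (A.1) gives $|z(s)|\le3s$. Hence $|z(s)|\le3s$ for all $s\ge s_0$.

We may therefore write the integral in (A.1) as $\int_{s_0}^\infty-\int_s^\infty$. The second part and its derivative are $O(e^{-s})$, uniformly in $\ell$. The remaining terms are a linear combination of $\gamma^{-1}\sin\gamma s$ and $\cos\gamma s$. By dominated convergence, its coefficients tend to those of $s$ and $1$ in (1.4). So, uniformly in $s\ge0$,
$$z(s)=\frac A\gamma\sin\gamma(s+B)+O(e^{-s}),\qquad z'(s)=A\cos\gamma(s+B)+O(e^{-s}),$$
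where $A\to\sqrt2$ and $B\to\mathsf k/\sqrt2$ as $\ell\to\infty$. Put $B'=B-\gamma^{-1}\arctan(\gamma/c)$, so that $B-B'\to1/\sqrt2$. Then
$$-e^{cs}\omega_\ell'(s)=cz(s)-z'(s)=\frac{\sqrt2A}\gamma\sin\gamma(s+B')+O(e^{-s}). \tag{A.2}$$
It follows that $\omega'_\ell$ has its first zero at
$$s^*=\ell-B'+o(1)=\ell+\frac{1-\mathsf k}{\sqrt2}+o(1),$$
and that $z(s^*)=-A(B-B')+o(1)\to-1$.

Define $q=-\omega_\ell(s^*)$, and let $Q(x)=\omega_\ell(s^*-x)$ for $x\ge0$ and $Q(x)=-q$ for $x\le0$. Then $Q$ is $C^1$ and non-decreasing, and it solves (2.14). Since $(\sqrt2-c)\ell\to0$, we have $q\sim e^{-\sqrt2s^*}$, which is (a). For $0\le x\le s^*$, (A.2) becomes
$$Q'(x)=(1+o(1))\,q\,e^{\sqrt2x}\left[\frac{\sqrt2A}\gamma\sin\gamma\big(x+o(1)\big)+O\big(e^{-(s^*-x)}\big)\right].$$
This gives (c) and (d). It also gives $Q'(x)/q\to2xe^{\sqrt2x}$ locally uniformly, which integrates to (b).

The decay at $+\infty$ is the exponential approach to the saddle. Finally, integrating the equation for $\omega_\ell$ gives
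$$\omega(0)\int_{-\infty}^0(1-\omega_\ell)\le\int_{-\infty}^0\omega_\ell(1-\omega_\ell)=c\,(1-\omega(0))-\tfrac12\omega_\ell'(0)\le C.$$
Hence $\int_0^\infty(1-Q)\le C\ell$. ∎
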